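\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\mass}{\mathbf{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}

\title{A Weyl Law for the Volume Spectrum in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

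\begin{document}
\maketitle

\begin{abstract}
We prove that if $\Ric\geq n-1$ and the volume of $M^n$ is not too small, then the $p$-width of $M$ is asymptotic to $\Vol(M)\sqrt{\lambda_p/2\pi}$ as $n\to\infty$, for $p$ superpolynomial and subexponential in $n$. In the same range we prove asymptotically sharp L\'evy--Gromov and Bishop inequalities for the widths.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\geq2$. Two sequences of min-max values are attached to it. The first is the spectrum $0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots$ of the Laplacian. The second is the volume spectrum $\omega_1\leq\omega_2\leq\dots$, where $\omega_p$ is the smallest maximal area of a $p$-sweepout of $M$ by hypersurfaces (see Section \ref{Section widths}). For example, the zero sets of polynomials of degree at most $d$ form a $p$-sweepout of the unit sphere $S^n$ with $p+1\geq\binom{n+d}{d}$, and the largest of them has area $d\Vol(S^{n-1})$.

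Gromov \cite{Gromov88,Gromov03} proposed to regard the widths as a nonlinear counterpart of the eigenvalues, and conjectured a Weyl law for them in every codimension. For hypersurfaces this is the following result of \cite{LMN}.

\begin{theorem}[Liokumovich--Marques--Neves, Weyl law]\label{Thm LMN}
There is a constant $\alpha(n)>0$ such that $\lim_{p\to\infty}\omega_p(M)p^{-1/n}=\alpha(n)\Vol(M)^{(n-1)/n}$ for every $M$.
\end{theorem}

The case of $1$-cycles was settled by Guth and Liokumovich \cite{GL} for $n=3$ and by Staffa \cite{StaCoarea,StaWeyl} for all $n$, by means of parametric coarea and isoperimetric inequalities. Wu \cite{Wu} recently proved the remaining cases.

These proofs compare the widths of one space with those of another, and they do not say what the widths are. Theorem \ref{Thm LMN} implies that $\omega_p/(\Vol(M)\sqrt{\lambda_p})$ has a universal limit, but the limit is known only for $n=2$. There Chodosh and Mantoulidis \cite{CM} proved that $\omega_p(S^2)=2\pi\lfloor\sqrt p\rfloor$, so that $\alpha(2)=\sqrt\pi$. To our knowledge, in dimension $n\geq3$ only a few initial widths of special manifolds have been computed. The bounds available under a curvature hypothesis \cite{GAL,Sabourau} involve unspecified dimensional constants. Marques and Neves \cite{MN} conjectured that nodal sets of sums of the first $p+1$ eigenfunctions are asymptotically optimal, and Talipov \cite{Talipov} showed that this is false.

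In this paper we show that in high dimensions the two spectra agree, with an explicit constant. We denote
\begin{equation}\label{Def d}
    d(n,p)=\frac{\log p}{\log(n/\log p)}.
\end{equation}
In the range of $p$ considered below, this is asymptotically the degree of the $p$-th spherical harmonic on $S^n$.

\begin{theorem}[Weyl law in high dimensions]\label{Thm Weyl}
For every $\varepsilon>0$ there exists $\delta>0$ with the following property. Let $\Ric_M\geq n-1$, let $n^{1/\delta}\leq p\leq e^{\delta n}$ and let $d=d(n,p)$. If $\Vol(M)\geq e^{-\delta d}\Vol(S^n)$, then
\begin{equation*}
    \bigg|\frac{\omega_p(M)}{\Vol(M)\sqrt{\lambda_p(M)/2\pi}}-1\bigg|\leq\varepsilon
    \qquad\text{and}\qquad
    \Big|\frac{\lambda_p(M)}{nd}-1\Big|\leq\varepsilon.
\end{equation*}
\end{theorem}

As in Theorem \ref{Thm LMN}, the leading term depends on $M$ only through its volume. The theorem applies to spheres and real projective spaces. When $d/\log n$ is large it also applies to complex projective spaces, whose volume is of order $n^{-1/2}\Vol(S^n)$ if $\Ric=n-1$. For the sphere it says that $\omega_p(S^n)\sim\sqrt d\,\Vol(S^{n-1})$. Thus polynomials overestimate the widths by a factor $\sqrt d$.

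Without any assumption on the volume we obtain the following comparison.

\begin{theorem}[L\'evy--Gromov and Bishop inequalities for the widths]\label{Thm comparison}
For every $\varepsilon>0$ there exists $\delta>0$ such that if $\Ric_M\geq n-1$ and $n^{1/\delta}\leq p\leq e^{\delta n}$, then
\begin{equation*}
    (1-\varepsilon)\frac{\Vol(M)}{\Vol(S^n)}\leq\frac{\omega_p(M)}{\omega_p(S^n)}\leq1+\varepsilon.
\end{equation*}
\end{theorem}

The lower bounds in both theorems come from the next result, in which $n$ and $p$ are unrestricted.

\begin{theorem}\label{Thm lower}
For every $\varepsilon>0$ there exists $C=C(\varepsilon)$ such that if $\Ric_M\geq n-1$, $d\geq1$ is an integer and $p>C^d(1+n/d)^{d-1}$, then
\begin{equation*}
    \omega_p(M)\geq(1-\varepsilon)\sqrt{\frac{(n-1)d}{2\pi}}\,\Vol(M).
\end{equation*}
\end{theorem}

For $d=1$ this follows from the L\'evy--Gromov isoperimetric inequality. For $d=2$ and $M=S^n$, the factor $\sqrt2$ is the one that appears in the density bound of Ilmanen and White \cite{IW} and, as $n\to\infty$, in the Solomon--Yau conjecture proved in \cite{OAI}.

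\begin{remark}
We only treat hypersurfaces, and we do not determine $\alpha(n)$, which concerns the limit $p\to\infty$ with $n$ fixed. If the first conclusion of Theorem \ref{Thm Weyl} persisted in that limit for large $n$, it would give $\alpha(n)\sim\sqrt{n/e}$. Section \ref{Section sketch} explains why our argument stops at $p=e^{\delta n}$.
\end{remark}

Section \ref{Section Preliminaries} collects the facts that we use about widths and heat flow. In Section \ref{Section sketch} we describe the argument on the sphere and indicate where its ingredients come from. Theorem \ref{Thm lower} is proved in Section \ref{Section lower}. In Section \ref{Section upper} we construct sweepouts that match it, and in Section \ref{Section proofs} we deduce Theorems \ref{Thm Weyl} and \ref{Thm comparison}.

\section{Preliminaries}\label{Section Preliminaries}

\subsection{The volume spectrum}\label{Section widths}

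Let $\mathcal B(M)$ be the space of mod $2$ boundaries $\partial E$ of sets of finite perimeter, with the flat topology. The sets themselves, with the $L^1$ topology, form a double cover of $\mathcal B(M)$ whose deck transformation is $E\mapsto M\setminus E$. The class $\bar\lambda\in H^1(\mathcal B(M);\Z_2)$ of this cover generates the cohomology ring \cite[Section 5]{MNindex}.

\begin{definition}
A $p$-sweepout is a continuous map $F:X\to\mathcal B(M)$, defined on a finite complex, such that $F^*\bar\lambda^p\neq0$. The $p$-width $\omega_p(M)$ is the infimum of $\sup_X\mass(F(x))$ over all $p$-sweepouts.
\end{definition}

\begin{remark}
Some authors also require that $F$ has no concentration of mass. This does not change the widths; see \cite[Section 5]{Zhou} and \cite[Remark 1.5]{Talipov}.
\end{remark}

From now on we rescale the metric by a factor $n-1$, so that $\Ric_M\geq1$. The model space is then the sphere $\mathbb S$ of dimension $n$ and radius $\sqrt{n-1}$. Integrals and norms are taken with respect to the normalized volume $\mu$, and we denote
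\begin{equation*}
    \Per(E)=\frac{\mass(\partial E)}{\Vol(M)},\qquad
    w_p(M)=\frac{\omega_p(M)}{\Vol(M)},\qquad
    \nu=\frac{\Vol(M)}{\Vol(\mathbb S)}\leq1.
\end{equation*}
The rescaling divides $\lambda_p$ by $n-1$ and $w_p$ by $\sqrt{n-1}$. We write $\|\cdot\|$ for the $L^2$ norm, $\gamma$ for the standard Gaussian density on $\R$, and $\Phi$ for its distribution function.

\subsection{Heat flow and Ricci curvature}

Let $P_s=e^{s\Delta}$, let $k_s(x,y)$ be its kernel with respect to $\mu$, and let $Q_s$ be the Hodge heat semigroup on $1$-forms. Let $Z(t)$ be the heat trace of $\mathbb S$. The following facts hold on every closed connected $n$-manifold with $\Ric\geq1$.
\begin{enumerate}[label=(H\arabic*)]
    \item\label{H1} $Q_s$ is self-adjoint, $\nabla P_s=Q_s\nabla$ and $|Q_s\beta|\leq e^{-s}P_s|\beta|$. This is a standard consequence of the Bochner formula.
    \item\label{H2} $\|\nabla P_sf\|_\infty\leq\|f\|_\infty/\sqrt{2s}$ and $\|P_s1_E-1_E\|_{L^1}\leq\sqrt{2s}\Per(E)$ \cite{Ledoux}.
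    \item\label{H3} $\int|\nabla_xk_s(x,y)|^2k_s(x,y)^{-1}d\mu(x)\leq\frac{n}{2s}$, by integrating the Li--Yau inequality \cite{LY}.
    \item\label{H4} $\nu Z(t)\leq k_t(x,x)\leq Z(t)$ for all $x$ and $t$. The lower bound is due to Cheeger and Yau \cite{CY}, and the upper bound to B\'erard and Gallot (see \cite[Chapter V]{Berard}).
    \item\label{H5} If $0<r\leq1$, then $\mu(B(x,r))\leq r^n/\nu$ and $\mu(B(x,r))\leq4\mu(B(x,r-\frac rn))$, by the Bishop and Bishop--Gromov inequalities.
\end{enumerate}

\begin{lemma}\label{Lemma Bochner}
If $a$ is smooth and $\chi$ is Lipschitz, then
\begin{equation*}
    \int\chi^2|\nabla^2a|^2\leq4\int\chi^2(\Delta a)^2+6\int|\nabla\chi|^2|\nabla a|^2.
\end{equation*}
\end{lemma}

\begin{proof}
The Bochner formula gives $|\nabla^2a|^2\leq(\Delta a)^2+\operatorname{div}(\nabla^2a\,\nabla a-\Delta a\,\nabla a)$. Multiply by $\chi^2$, integrate by parts and apply Young's inequality.
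\end{proof}

\begin{lemma}\label{Lemma Z}
Let $\delta$ be small, $1\leq D\leq\delta n$ and $|\theta|\leq1$. Then
\begin{equation*}
    \log Z\big(\log(n/D)+\theta\big)=De^{-\theta}\big(1+O(\delta\log(1/\delta))\big).
\end{equation*}
\end{lemma}

\begin{proof}
The eigenvalues of $\mathbb S$ are $j+\frac{j^2}{n-1}$, and their multiplicities $m_j$ satisfy $\sum m_jx^j=(1+x)(1-x)^{-n}$. Put $x=e^{-t}$. Then $\log Z(t)\leq\frac{(n+1)x}{1-x}$. Since $m_j\geq n^j/j!$, Jensen's inequality for the Poisson distribution of mean $nx$ gives $\log Z(t)\geq nx-t\frac{n^2x^2+nx}{n-1}$. Now take $x=De^{-\theta}/n$.
\end{proof}

\section{Motivation and sketch of the proof on the sphere}\label{Section sketch}

This section is informal and is not used in the proofs.

A random spherical harmonic with eigenvalue $K^2$ and variance one has gradient of length about $K$. By the Kac--Rice formula its nodal set has normalized area about $K/\sqrt{2\pi}$, as computed by B\'erard \cite{BerardNodal}. As in Milman's proof of Dvoretzky's theorem (see \cite{MS}), one expects every function in a large random subspace to behave in this way. This gives the upper bound. On a general manifold we replace the harmonics by the heat kernel embedding of \cite{BBG}, and we add smaller and smaller random corrections to control the exact zero level.

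For the lower bound, the Borsuk--Ulam theorem produces a member of the sweepout whose sign function is orthogonal to the first $p$ eigenfunctions. This information alone should not give the right constant. On a flat torus, the sign of $\cos Kx_1$ has no frequency below $K$, and its perimeter is only $K/\pi$. We use instead the functional
\begin{equation*}
    v\mapsto\int\sqrt{K^2I(v)^2+|\nabla v|^2},\qquad I=\gamma\circ\Phi^{-1},
\end{equation*}
introduced by Bobkov \cite{Bobkov} and used by Bakry and Ledoux \cite{BL} to prove isoperimetric inequalities. It equals the perimeter on indicator functions and $K/\sqrt{2\pi}$ at the symmetric point $v=\frac12$. If its Hessian has at most $q$ negative eigenvalues everywhere, then its sublevel sets have homotopy dimension at most $q$, as in the proof of the Lefschetz theorem by Andreotti and Frankel \cite{AF}. So there is no $(q+1)$-sweepout below the level $K/\sqrt{2\pi}$. Gaspar and Guaraco \cite{GG} studied the analogous equivariant min-max problem for the Allen--Cahn energy.

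The difficulty is that the Hessian is $-\Delta_\psi-K^2$, where $\Delta_\psi$ is a Laplacian with a weight $\psi^2$ depending on $v$. A weight can create many small eigenvalues. For instance, a weight supported on $N$ separate pieces creates $N$ zero eigenvalues. However, this costs $\int|\nabla\psi|^2\gtrsim\log N$. In contrast, raising the degree $d$ of a harmonic by one costs one unit of energy and multiplies the number of harmonics by about $n/d$. When $n/d$ is large, the second mechanism is far more efficient than the first. This is the reason for the restriction $p\leq e^{\delta n}$.

To separate the two mechanisms we apply the heat flow to a matrix-valued density. Matrix-valued versions of the Bakry--\'Emery method appear in \cite{HT}. The two quadratic forms that we use to measure the gradient are, up to normalization, the extreme monotone metrics of Petz \cite{Petz}.

\section{The lower bound}\label{Section lower}

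\subsection{Counting eigenvalues with a weight}

The point of the next result is that $J$, which measures the roughness of the weight, affects the constant $C$ but not the exponent $d-1$.

\begin{proposition}\label{Prop count}
Given $\eta\in(0,1)$ and $J\geq1$ there exists $C=C(\eta,J)$ with the following property. Let $Y$ be a closed connected $m$-manifold with $\Ric\geq1$, let $\psi\in C^\infty(Y)$ and let $d\geq1$ be an integer. Let $\mathcal V$ be an $N$-dimensional space of smooth functions such that every nonzero $\varphi\in\mathcal V$ satisfies $\psi\varphi\not\equiv0$ and
\begin{equation*}
    \int\psi^2|\nabla\varphi|^2\leq(1-\eta)d\int\psi^2\varphi^2,\qquad
    \int|\nabla\psi|^2\varphi^2\leq Jd\int\psi^2\varphi^2.
\end{equation*}
Then $N\leq C^d(1+m/d)^{d-1}$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The matrix density.} Choose a basis $\varphi_1,\dots,\varphi_N$ of $\mathcal V$ which is orthonormal for the weight $\psi^2$. Let $V=N^{-1/2}(\varphi_1,\dots,\varphi_N)^T$ and $\Xi=\psi V$. Then
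\begin{equation*}
    \int\Xi\,\Xi^T=\frac{\Id}{N},\qquad\int\psi^2|\nabla V|^2\leq(1-\eta)d,\qquad\int|\nabla\psi|^2|V|^2\leq Jd.
\end{equation*}
Set $F_s=P_s(\Xi\,\Xi^T)$. This matrix is positive definite for $s>0$, and it converges to $\Id/N$ as $s\to\infty$. By \ref{H1} we have $\nabla F_s=U_s+W_s$, where
\begin{equation*}
    U_s=Q_s\big(\psi\nabla V\,\Xi^T+\psi\,\Xi\,\nabla V^T\big),\qquad W_s=Q_s\big(2\nabla\psi\,V\Xi^T\big)
\end{equation*}
are $1$-forms with values in symmetric matrices.

Fix $s>0$. At each point let $\kappa_1,\dots,\kappa_N$ be the eigenvalues of $F_s$, and write matrices in an orthonormal eigenbasis. For a symmetric matrix-valued $1$-form $A$ define
\begin{equation*}
    \cS(A)=\int\sum_{i,j}\frac{|A_{ij}|^2}{\kappa_i+\kappa_j},\qquad
    \cR(A)=\int\sum_{i,j}\frac{|A_{ij}|^2}{\kappa_j}\geq\cS(A).
\end{equation*}
We claim that
\begin{equation}\label{Eq three bounds}
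    \cS(U_s)\leq2(1-\eta)de^{-2s},\qquad\cR(W_s)\leq4Jde^{-2s},\qquad\cR(\nabla F_s)\leq\frac m{2s}.
\end{equation}

Let $B$ be any matrix-valued $1$-form. The definition of $F_s$ gives
\begin{equation*}
    \|B\|_s^2:=\iint k_s(x,y)|B(x)\Xi(y)|^2=\int\sum_{i,j}\kappa_j|B_{ij}|^2.
\end{equation*}
For each $y$, apply \ref{H1} to the form $x\mapsto B(x)\Xi(y)$. Integrating in $y$ gives $\|(Q_sB)\Xi\|\leq e^{-s}\|B\|_s$.

First let $B$ be the symmetric solution of $F_sB+BF_s=U_s$. Then $\|B\|_s^2=\frac12\cS(U_s)$ and
\begin{equation*}
    \cS(U_s)=\int\langle U_s,B\rangle=2\int\langle\psi\nabla V,(Q_sB)\Xi\rangle\leq2e^{-s}\sqrt{(1-\eta)d\,\cS(U_s)/2}.
\end{equation*}
Next let $B=W_sF_s^{-1}$. Then $\|B\|_s^2=\cR(W_s)$ and
\begin{equation*}
    \cR(W_s)=\int\langle W_s,B\rangle=2\int\langle\nabla\psi\,V,(Q_sB)\Xi\rangle\leq2e^{-s}\sqrt{Jd\,\cR(W_s)}.
\end{equation*}
Finally let $B=(\nabla F_s)F_s^{-1}$. By \ref{H3} and the identity $\int|\Xi|^2=1$,
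\begin{equation*}
    \cR(\nabla F_s)=\iint\langle\nabla_xk_s(x,y)\,\Xi(y),B(x)\Xi(y)\rangle\leq\sqrt{\frac{m}{2s}\cR(\nabla F_s)}.
\end{equation*}
This proves (\ref{Eq three bounds}).

\textbf{Step 2. A staircase entropy.} Let $\Lambda\geq2$ be a constant to be chosen, and let $L=\Lambda+\log(1+m/d)$. Choose a smooth function $g:\R\to[0,d]$ with $0\leq g'\leq2/\Lambda$ which increases by $1$ on each of the intervals
\begin{equation*}
    [\Lambda+l(\Lambda+L),\,2\Lambda+l(\Lambda+L)],\qquad0\leq l\leq d-1,
\end{equation*}
and is locally constant elsewhere. Then $g=0$ on $(-\infty,\Lambda]$ and $g=d$ on $[t_*,\infty)$, where $t_*=2d\Lambda+(d-1)\log(1+m/d)$. Moreover $g$ increases by at most $1$ on any interval of length $L$. Define
\begin{equation*}
    G(\kappa)=\int_0^\kappa g(-\log y)\,dy,\qquad H(s)=\int\Tr G(F_s).
\end{equation*}

Suppose that $\log N\geq t_*$. We will reach a contradiction, which proves the proposition with $C=e^{2\Lambda}$. We have $H(\infty)=NG(1/N)=d$. Since $F_0$ has rank at most one and $G\leq de^{-\Lambda}$, we have $H(0)\leq de^{-\Lambda}$. Integration by parts and the formula for the derivative of a matrix function give
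\begin{equation*}
    H'(s)=\int\sum_{i,j}c_{ij}|(\nabla F_s)_{ij}|^2,\qquad c_{ij}=\frac{g(-\log\kappa_j)-g(-\log\kappa_i)}{\kappa_i-\kappa_j}\geq0,
\end{equation*}
where $c_{ij}$ is defined by continuity when $\kappa_i=\kappa_j$.

\textbf{Step 3. The growth of $H$.} Suppose $\kappa_i\geq\kappa_j$ and let $r=\log(\kappa_i/\kappa_j)$. Then $\kappa_i-\kappa_j=(\kappa_i+\kappa_j)\tanh(r/2)$ and $\kappa_i-\kappa_j\geq r\kappa_j$.

If $r\leq L$, the numerator of $c_{ij}$ is at most $\min\{1,2r/\Lambda\}$. As $r\coth(r/2)$ is increasing, we obtain
\begin{equation*}
    c_{ij}\leq\frac{\coth(\Lambda/4)}{\kappa_i+\kappa_j}\qquad\text{and}\qquad c_{ij}\leq\frac2\Lambda\Big(\frac1{\kappa_i}+\frac1{\kappa_j}\Big).
\end{equation*}
We use the first bound for $U_s$ and the second for $W_s$. By the triangle inequality and (\ref{Eq three bounds}), these pairs contribute to $H'(s)$ at most
\begin{equation*}
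    \Big(\sqrt{\coth(\Lambda/4)\cS(U_s)}+\sqrt{4\cR(W_s)/\Lambda}\Big)^2
    \leq2de^{-2s}\Big(\sqrt{(1-\eta)\coth(\Lambda/4)}+\sqrt{8J/\Lambda}\Big)^2.
\end{equation*}

If $r>L$, the numerator is at most $2r/L\leq2e^{(r-L)/2}$, and $\coth(r/2)\leq\frac32$. Hence
\begin{equation*}
    c_{ij}\leq\frac{3e^{(r-L)/2}}{\kappa_i+\kappa_j}\leq3e^{-L/2}\Big(\frac1{\kappa_i+\kappa_j}\Big)^{1/2}\Big(\frac1{\kappa_i}+\frac1{\kappa_j}\Big)^{1/2}.
\end{equation*}
By (\ref{Eq three bounds}) we have $\cS(\nabla F_s)\leq12Jde^{-2s}$, and by the choice of $L$ we have $e^{-L}m\leq e^{-\Lambda}d$. So by Cauchy--Schwarz these pairs contribute at most
\begin{equation*}
    3e^{-L/2}\sqrt{2\cS(\nabla F_s)\cR(\nabla F_s)}\leq3\sqrt{12J}\,e^{-\Lambda/2}\,d\,\frac{e^{-s}}{\sqrt s}.
\end{equation*}

Integrating over $s\in(0,\infty)$ and dividing by $d$, we conclude that
\begin{equation*}
    1-e^{-\Lambda}\leq\Big(\sqrt{(1-\eta)\coth(\Lambda/4)}+\sqrt{8J/\Lambda}\Big)^2+3\sqrt{12\pi J}\,e^{-\Lambda/2}.
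\end{equation*}
This is false if $\Lambda$ is large in terms of $\eta$ and $J$.
\end{proof}

\subsection{Definition of the functional $\cE$}

Fix $\eta\in(0,\frac1{10})$ and an integer $d\geq1$. In the rest of Section \ref{Section lower}, $C$ denotes constants that depend only on $\eta$. Let
\begin{equation*}
    K^2=(1-2\eta)d,\qquad\tau=\eta^2/K^2,\qquad R=(1-\tau\Delta)^{-1}=\int_0^\infty e^{-t}P_{\tau t}\,dt.
\end{equation*}
The function $I=\gamma\circ\Phi^{-1}$ is concave on $[0,1]$, vanishes at the endpoints, and satisfies $I(1-v)=I(v)$, $II''=-1$ and $I(\frac12)=1/\sqrt{2\pi}$.

\begin{definition}
Given a measurable function $u:M\to[-1,1]$, we set $v=\frac12+\frac{1-\eta}2Ru$ and
\begin{equation*}
    \cE(u)=\int\sqrt{K^2I(v)^2+|\nabla v|^2}+\eta K\int u^2.
\end{equation*}
\end{definition}

The function $v$ takes values in $[\frac\eta2,1-\frac\eta2]$, and $R$ is bounded from $L^2$ to $H^1$. Therefore $\cE$ is continuous in $L^2$. It is even, and $\cE(0)=K/\sqrt{2\pi}$.

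\begin{lemma}\label{Lemma sets}
If $\Per(E)\leq K$, then $\cE(2\cdot1_E-1)\leq\Per(E)+K(I(2\eta)+\eta)$.
\end{lemma}

\begin{proof}
Here $v=\frac\eta2+(1-\eta)R1_E$. By \ref{H1} we have $\int|\nabla v|\leq\Per(E)$. By \ref{H2} we have $\int|v-1_E|\leq\frac\eta2+\sqrt{\pi\tau/2}\,K\leq2\eta$. Since $I(v)=I(|v-1_E|)$, Jensen's inequality gives $\int I(v)\leq I(2\eta)$.
\end{proof}

\subsection{The Morse index of $\cE$}

\begin{proposition}\label{Prop index}
Let $u:M\to[-1,1]$ be smooth. If the Hessian of $\cE$ at $u$ is negative definite on a finite-dimensional space of smooth functions, then that space has dimension at most $C^d(1+n/d)^{d-1}$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The Hessian.} By \ref{H2} and the identity $\tau\Delta Ru=Ru-u$, we have $|\nabla v|\leq CK$ and $|\Delta v|\leq CK^2$. Define
\begin{equation*}
    a=\frac{\Phi^{-1}(v)}K,\qquad\rho=\frac{I(v)}{\sqrt{1+|\nabla a|^2}}.
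\end{equation*}
Then $\nabla v=KI(v)\nabla a$, and
\begin{equation}\label{Eq bounds a}
    |a|+|\nabla a|\leq C,\quad|\Delta a|\leq CK,\quad C^{-1}\leq\rho\leq1,\quad|\nabla\rho|\leq C(K+|\nabla^2a|).
\end{equation}

A variation $\dot u$ of $u$ induces the variation $\dot v=\frac{1-\eta}2R\dot u$ of $v$. We write $\dot v=I(v)\varphi$, so that $\dot u\mapsto\varphi$ is linear and injective. The first integrand in $\cE$ is the length of the vector $T=(KI(v),\nabla v)$, whose variations are
\begin{equation*}
    \dot T=I'(v)\varphi\,T+(0,I(v)\nabla\varphi),\qquad\ddot T=(KI''(v)\dot v^2,0).
\end{equation*}
The second variation of $|T|$ is $(|\dot T^\perp|^2+\langle T,\ddot T\rangle)/|T|$, where $\perp$ denotes the component orthogonal to $T$. Using $II''=-1$, we find that the Hessian of $\cE$ is
\begin{equation*}
    \frac1K\int\rho\Big(|\nabla\varphi|^2-\frac{\langle\nabla a,\nabla\varphi\rangle^2}{1+|\nabla a|^2}-K^2\varphi^2\Big)+2\eta K\int\dot u^2.
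\end{equation*}

Suppose that this is negative, and let $b=\langle\nabla a,\nabla\varphi\rangle/(1+|\nabla a|^2)$. The first two terms in the parentheses add up to $|\nabla\varphi-b\nabla a|^2+b^2$. Hence
\begin{equation}\label{Eq negative}
    \int\rho\big(|\nabla\varphi-b\nabla a|^2+b^2\big)\leq K^2\int\rho\varphi^2\qquad\text{and}\qquad\|\dot u\|\leq C\|\varphi\|.
\end{equation}
By the spectral theorem, $\|\nabla\dot v\|\leq CK\|\dot u\|$ and $\|\Delta\dot v\|\leq CK^2\|\dot u\|$. The pointwise bounds on $v$ then give $\|\nabla\varphi\|\leq CK\|\varphi\|$ and $\|\Delta\varphi\|\leq CK^2\|\varphi\|$. Lemma \ref{Lemma Bochner} applied to $\varphi$ with $\chi=1$ gives $\|\nabla^2\varphi\|\leq CK^2\|\varphi\|$. Applying it to $a$ with $\chi=\varphi$ and with $\chi=|\nabla\varphi|$, we get
\begin{equation}\label{Eq form bound}
    \int\big(K^2+|\nabla^2a|^2\big)\big(\varphi^2+K^{-2}|\nabla\varphi|^2\big)\leq CK^2\|\varphi\|^2.
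\end{equation}
Since $|\nabla b|\leq C(|\nabla^2\varphi|+|\nabla^2a||\nabla\varphi|)$, it follows that
\begin{equation}\label{Eq grad b}
    \int\rho|\nabla b|^2\leq C_1K^4\int\rho\varphi^2,\qquad C_1=C_1(\eta)\geq1.
\end{equation}

\textbf{Step 2. Adding a variable.} The form in (\ref{Eq negative}) is a weighted Dirichlet energy on the graph of $a$. In order to apply Proposition \ref{Prop count}, we thicken this graph. Let $\theta=K^{-1}\sqrt{\eta/C_1}\leq1$. By (\ref{Eq bounds a}) we can choose an integer $\ell=\ell(\eta)$ such that $|a|+1\leq\sqrt{\ell-1}$. Let $Y$ be the product of $M$ with the $\ell$-sphere of radius $\sqrt{\ell-1}$, so that $\Ric_Y\geq1$. Let $z$ be the signed distance to an equator of that sphere. For $|z|\leq\sqrt{\ell-1}$, the distribution of $z$ has a smooth positive density $h$ with $|h'|\leq Ch$.

Fix an even function $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta^2=1$, and let $c=\int t^2\zeta(t)^2dt\leq1$. On $Y$ define
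\begin{equation*}
    \psi=\sqrt{\frac{\rho}{\theta h(z)}}\;\zeta\Big(\frac{z-a}\theta\Big),\qquad\tilde\varphi=\varphi+(z-a)b.
\end{equation*}
We cut $\tilde\varphi$ off away from the support of $\psi$ so that it is smooth. It depends linearly on $\varphi$. On that support,
\begin{equation*}
    |\nabla\tilde\varphi|^2=|\nabla\varphi-b\nabla a+(z-a)\nabla b|^2+b^2.
\end{equation*}
When we integrate in $z$, the terms that are odd in $z-a$ disappear. By (\ref{Eq negative}) and (\ref{Eq grad b}),
\begin{align*}
    \int_Y\psi^2\tilde\varphi^2&=\int_M\rho(\varphi^2+c\theta^2b^2)\geq\int_M\rho\varphi^2,\\
    \int_Y\psi^2|\nabla\tilde\varphi|^2&=\int_M\rho\big(|\nabla\varphi-b\nabla a|^2+b^2+c\theta^2|\nabla b|^2\big)\leq(1+\eta)K^2\int_M\rho\varphi^2.
\end{align*}
By (\ref{Eq bounds a}) we have $h(z)|\nabla\psi|^2\leq C\theta^{-1}(K^2+|\nabla^2a|^2)$. Also $\psi$ is supported in $\{|z-a|\leq\theta\}$, and $|b|\leq|\nabla\varphi|$. So (\ref{Eq form bound}) gives
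\begin{equation*}
    \int_Y|\nabla\psi|^2\tilde\varphi^2\leq CK^2\int_M\rho\varphi^2.
\end{equation*}
Since $(1+\eta)K^2\leq(1-\eta)d$, Proposition \ref{Prop count} applies to the space of the functions $\tilde\varphi$, with $m=n+\ell$ and $J=C$. The result follows because $1+m/d\leq(1+\ell)(1+n/d)$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm lower}}

Let $q$ be the integer part of the bound in Proposition \ref{Prop index}. We will show that if $p>q$, then
\begin{equation}\label{Eq lower eta}
    w_p(M)\geq K\Big(\frac1{\sqrt{2\pi}}-I(2\eta)-\eta\Big).
\end{equation}
Taking $\eta$ small and undoing the rescaling gives the theorem.

Suppose that $F:X\to\mathcal B(M)$ is a $p$-sweepout whose normalized masses are all smaller than the right hand side of (\ref{Eq lower eta}). Let $\tilde X\to X$ be the double cover with class $F^*\bar\lambda$. The lift of $F$ gives an odd continuous map $x\mapsto u_x=2\cdot1_{E_x}-1$ from $\tilde X$ to $L^2$. By Lemma \ref{Lemma sets}, $\cE(u_x)<\cE(0)$ for every $x$.

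We first pass to finite dimensions. Let $\chi_1,\dots,\chi_l$ be a smooth nonnegative partition of unity, with no $\chi_i$ identically zero. For $t$ in the open cube $\mathcal Q=(-1,1)^l$, set $f(t)=\cE(\sum t_i\chi_i)$. This function is smooth, even and nonnegative. By Proposition \ref{Prop index}, its Hessian has at most $q$ negative eigenvalues at each point.

The operators $u\mapsto\sum_i\chi_i\int u\chi_i/\int\chi_i$ are contractions of $L^2$. They converge strongly to the identity as the diameters of the supports tend to zero, and so they converge uniformly on the compact set $\{u_x\}$. Therefore, for a fine partition and for $\beta<1$ close to $1$, the formula $t_i(x)=\beta\int u_x\chi_i/\int\chi_i$ defines an odd continuous map $t:\tilde X\to\mathcal Q$ with $f(t(x))<f(0)$.

Now let $\tilde f(t)=f(t)-\epsilon\sum\log(1-t_i^2)$, with $\epsilon>0$ so small that $\tilde f(t(x))<f(0)$ for all $x$. The function $\tilde f$ is proper, and its Hessian has at least $l-q$ positive eigenvalues everywhere. Choose a regular value $c$ between $\max\tilde f(t(x))$ and $f(0)=\tilde f(0)$. The set $\{\tilde f\leq c\}$ is a compact symmetric manifold with boundary which does not contain $0$. Let $\Omega$ be its quotient by $\pm1$.

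A $C^2$-small perturbation of $\tilde f$, supported in the interior of $\Omega$, is a Morse function whose critical points have index at most $q$. Hence $\Omega$ has the homotopy type of a complex of dimension at most $q$. The map $t$ descends to a map $X\to\Omega$, and it pulls back the class of the double cover of $\Omega$ to $F^*\bar\lambda$. It follows that $F^*\bar\lambda^{q+1}=0$, which contradicts $p>q$. \qed

\section{The upper bound}\label{Section upper}

In this section $n$ is larger than an absolute constant, $1\leq p\leq e^n$, and
\begin{equation*}
    \sigma=\big(\nu^{1/n}/n\big)^6\leq n^{-6}.
\end{equation*}

\subsection{From Gaussian fields to sweepouts}

Let $\Psi$ be a Lipschitz map from $M$ to a separable Hilbert space. We denote by $|\nabla\Psi|$ the Hilbert--Schmidt norm of its differential. The Gaussian field of $\Psi$ is $\xi=\sum g_i\langle b_i,\Psi\rangle$, where $(b_i)$ is an orthonormal basis and the $g_i$ are independent standard Gaussians. It is a random element of $H^1(M)$. At almost every point it satisfies
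\begin{equation*}
    \E\xi^2=|\Psi|^2,\qquad\E[\xi\nabla\xi]=\tfrac12\nabla|\Psi|^2,\qquad\E|\nabla\xi|^2=|\nabla\Psi|^2.
\end{equation*}

\begin{definition}
We say that $\Psi$ is $s$-spread if $\frac12\leq|\Psi|\leq1$ and $\|\langle g,\Psi\rangle\|_{H^1}\leq s^3p^{-1/2}|g|$ for every vector $g$.
\end{definition}

\begin{lemma}\label{Lemma balls}
For every $0<s\leq\sigma$ there exists an $s$-spread map $\Psi_s$ with $|\Psi_s|=1$ and $|\nabla\Psi_s|\leq2n/\sqrt s$.
\end{lemma}

\begin{proof}
Let $r=\sqrt s$. Define $\Theta(x)=(r-\dist(x,\cdot))_+\in L^2(M)$ and $\Psi_s=\Theta/|\Theta|$. We have $|\nabla\Theta|^2\leq\mu(B(x,r))$, and \ref{H5} gives $|\Theta|^2\geq\frac{r^2}{4n^2}\mu(B(x,r))$. Thus $|\nabla\Psi_s|\leq2n/r$. The function $\Psi_s(x)$ and its derivatives in $x$ are supported in the closed ball of radius $r$ about $x$. By Cauchy--Schwarz, Fubini's theorem and \ref{H5},
\begin{equation*}
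    \|\langle g,\Psi_s\rangle\|_{H^1}\leq\frac{3n}r\sqrt{r^n/\nu}\,|g|=3n\nu^{-1/2}s^{n/4-7/2}\,s^3|g|.
\end{equation*}
For $n\geq42$ we have $s^{n/4-7/2}\leq\sigma^{n/6}=\nu n^{-n}$. The result follows because $3n^{1-n}\leq e^{-n/2}\leq p^{-1/2}$.
\end{proof}

For $s>0$ let $\gamma_s(y)=s^{-1}\gamma(y/s)$, and for $f\in H^1(M)$ let
\begin{equation*}
    B_s(f)=\int\gamma_s(f)(1+|\nabla f|).
\end{equation*}
The values of a linear map $f:\R^{p+1}\to H^1(M)$ are denoted by $f_a$. Suprema over $a$ are taken over the unit sphere $S^p$.

\begin{lemma}\label{Lemma step}
Let $0<s\leq\sigma$, $1\leq K\leq1/\sigma$ and $0<c\leq1$. Let $\Psi$ be $s$-spread with Gaussian field $\xi$, and let $f:\R^{p+1}\to H^1(M)$ be linear with $\sup_a\|f_a\|_{H^1}+2c\|\Psi\|_{H^1}\leq4K$. Then there exists a linear map $f'$ such that for all $a\in S^p$
\begin{gather*}
    \|f_a'-f_a\|\leq2c,\qquad\|f_a'-f_a\|_{H^1}\leq2c\|\Psi\|_{H^1},\\
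    B_s(f_a')\leq\sup_b\E B_s(f_b+c\xi)+10K\sqrt s.
\end{gather*}
\end{lemma}

\begin{proof}
If $\|u\|_{H^1}\leq4K$ and $u'\in H^1$ is arbitrary, then
\begin{equation*}
    B_s(u)-B_s(u')\leq5K\|\gamma_s'\|_\infty\|u-u'\|+\|\gamma_s\|_\infty\|\nabla(u-u')\|\leq2Ks^{-2}\|u-u'\|_{H^1}.
\end{equation*}
So the function $\tilde B(u)=\inf_{u'}\big(B_s(u')+2Ks^{-2}\|u-u'\|_{H^1}\big)$ is $2Ks^{-2}$-Lipschitz, is at most $B_s$, and equals $B_s$ on the ball of radius $4K$.

Let $\xi_0,\dots,\xi_p$ be independent copies of $\xi$. Set $\xi_a=\sum a_i\xi_i$ and $f_a'=f_a+c\xi_a$. For each $a\in S^p$, the field $\xi_a$ has the law of $\xi$. Since $\Psi$ is $s$-spread, Gaussian concentration shows that a $1$-Lipschitz function of $\xi_a\in H^1$ exceeds its mean by $s^{5/2}$ with probability at most $e^{-p/2s}$.

Take an $s^4$-net in $S^p$ with at most $(3/s^4)^{p+1}$ points. As $3(3/s^4)^{p+1}e^{-p/2s}<1$, there is a realization such that at every point $a$ of the net
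\begin{gather*}
    \|\xi_a\|\leq1+s^{5/2},\qquad\|\xi_a\|_{H^1}\leq\|\Psi\|_{H^1}+s^{5/2},\\
    \tilde B(f_a')\leq\E B_s(f_a+c\xi)+2K\sqrt s.
\end{gather*}
By linearity, the first two bounds hold on all of $S^p$ after division by $1-s^4$. This gives the first two claims, and it shows that $\|f_a'\|_{H^1}\leq4K$. Hence $B_s(f_a')=\tilde B(f_a')$. Passing from the net to $S^p$ increases this quantity by at most $2Ks^{-2}\cdot4Ks^4\leq8K\sqrt s$.
\end{proof}

\begin{proposition}\label{Prop sweepout}
Let $1\leq K\leq1/\sigma$ and $\frac12\leq\beta\leq1$. If there is a $\sigma$-spread map $\Psi$ with $|\Psi|\geq\beta$ and $\int|\nabla\Psi|^2\leq K^2$, then
\begin{equation*}
    w_p(M)\leq A:=\Big(1+\frac1n\Big)\frac{K+1}{\beta\sqrt{2\pi}}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $s_j=2^{-j}\sigma$. We construct linear maps $f^j:\R^{p+1}\to H^1(M)$ by induction.

Let $\xi$ be the Gaussian field of $\Psi$. At almost every point we have $\E\gamma_\sigma(\xi)\leq1/(\beta\sqrt{2\pi})$. Weighting a centered Gaussian vector by $\gamma_\sigma(\xi)$ decreases its covariance, so $\E[\gamma_\sigma(\xi)|\nabla\xi|]\leq|\nabla\Psi|\,\E\gamma_\sigma(\xi)$. Lemma \ref{Lemma step} with $f=0$ and $c=1$ gives $f^0$ such that
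\begin{equation*}
    \|f_a^0\|_{H^1}\leq3K,\qquad B_{s_0}(f_a^0)\leq\frac{K+1}{\beta\sqrt{2\pi}}+10K\sqrt{s_0}.
\end{equation*}

Given $f^{j-1}$, we obtain $f^j$ from Lemma \ref{Lemma step} with $s=s_j$, $c=\sqrt3\,s_j$ and the map $\Psi_{s_j}$ of Lemma \ref{Lemma balls}. The $H^1$ norms increase by at most $11n\sqrt{s_j}$. The sum of these numbers is less than $1$, so the hypothesis of Lemma \ref{Lemma step} holds at every step.

Let $\xi$ now be the field of $\Psi_{s_j}$. Since $|\Psi_{s_j}|=1$, at almost every point $\xi$ is a standard Gaussian independent of $\nabla\xi$. Since $s_j^2+c^2=s_{j-1}^2$, for any $u\in H^1$ we have
\begin{equation*}
    \E\gamma_{s_j}(u+c\xi)=\gamma_{s_{j-1}}(u),\qquad\E|\nabla u+c\nabla\xi|\leq|\nabla u|+4n\sqrt{s_j}.
\end{equation*}
Therefore
\begin{equation*}
    \sup_aB_{s_j}(f_a^j)\leq(1+4n\sqrt{s_j})\sup_aB_{s_{j-1}}(f_a^{j-1})+10K\sqrt{s_j}.
\end{equation*}
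As $\sum_j\sqrt{s_j}\leq4n^{-3}$, we conclude that $B_{s_j}(f_a^j)\leq A$ for all $j$ and all $a\in S^p$.

The maps $f^j$ converge to a linear map $f$ with $\|f_a-f_a^j\|\leq4s_j$. Let $\Lambda_j=\sqrt{\log(1/s_j)}$. The bound on $B_{s_j}$ and Chebyshev's inequality give
\begin{equation*}
    \mu\{|f_a^j|\leq\Lambda_js_j\}\leq A\sqrt{2\pi s_j},\qquad\mu\{|f_a-f_a^j|\geq\Lambda_js_j\}\leq16\Lambda_j^{-2}.
\end{equation*}
Outside these two sets $f_a$ is nonzero and has the sign of $f_a^j$. Hence, for every $a\in S^p$, the function $f_a$ is nonzero almost everywhere, and $\Phi(f_a^j/s_j)$ converges in $L^1$ to the indicator function of $E_a=\{f_a>0\}$. By lower semicontinuity,
\begin{equation*}
    \Per(E_a)\leq\liminf_{j\to\infty}\int\gamma_{s_j}(f_a^j)|\nabla f_a^j|\leq A.
\end{equation*}
Because the zero sets are null, $a\mapsto E_a$ is continuous in $L^1$ and $E_{-a}=M\setminus E_a$. So $[a]\mapsto\partial E_a$ is a continuous map $\mathbb{RP}^p\to\mathcal B(M)$ which pulls back $\bar\lambda$ to the generator. This is a $p$-sweepout.
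\end{proof}

\subsection{Definition of $\Psi$ by the heat kernel}

\begin{proposition}\label{Prop upper}
For every $\eta\in(0,\frac1{10})$ there exists $\delta_1>0$ with the following property. Suppose that $n\geq\delta_1^{-2}$, $\delta_1^{-1}\leq D\leq\delta_1n$, $\nu\geq e^{-\delta_1D}$ and $p\leq(n/D)^{(1-2\eta)D}$. Then
\begin{equation*}
    w_p(M)\leq(1+4\eta)\sqrt{D/2\pi}\qquad\text{and}\qquad\lambda_p(M)\leq(1+\eta)D.
\end{equation*}
\end{proposition}

\begin{proof}
Here $C$ denotes absolute constants, and $\delta_1$ is taken small in terms of $\eta$. Let $(e_j)$ be an orthonormal basis of eigenfunctions and let
\begin{equation*}
    q_t(x)=k_t(x,x)=\sum_je^{-\lambda_jt}e_j(x)^2\geq1.
\end{equation*}
Fix $t=\log(n/D)$ and write $q=q_t$. By \ref{H4} and Lemma \ref{Lemma Z},
\begin{equation}\label{Eq log q}
    \big|\log q_{t+\theta}(x)-De^{-\theta}\big|\leq\frac{\eta^2D}{16}\qquad\text{for all }x\in M\text{ and }|\theta|\leq1.
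\end{equation}

\textbf{Step 1. Consequences of (\ref{Eq log q}).} The function $\log q_t(x)$ is convex in $t$. Taking $\theta=-\eta$ we obtain
\begin{equation}\label{Eq energy}
    -\partial_t\log q\leq(1+\eta)D.
\end{equation}
Taking $\theta=-1$ we obtain $q_{t-2/D}\leq e^4q$.

The terms of $q$ with $\lambda_j<(1-\eta)D$ add up to at most $e^{\eta(1-\eta)D/2}q_{t+\eta/2}$. Those with $\lambda_j>(1+\eta)D$ add up to at most $e^{-\eta(1+\eta)D/2}q_{t-\eta/2}$. By (\ref{Eq log q}), each of these quantities is at most $e^{-\eta^2D/8}q$. So if $\mathcal J=\{j:|\lambda_j-D|\leq\eta D\}$, then
\begin{equation}\label{Eq window}
    \sum_{j\in\mathcal J}e^{-\lambda_jt}e_j^2\geq(1-\eta)q.
\end{equation}
Integrating gives $\#\mathcal J\geq(1-\eta)(n/D)^{(1-\eta)D}>p$, which proves the bound on $\lambda_p$.

\textbf{Step 2. The gradient of $q$.} Fix $x$, and let $f=k_{t/2}(x,\cdot)$ and $s=1/D$. Then $\|f\|^2=q(x)$ and $\nabla q(x)=2\nabla P_{t/2}f(x)$. By \ref{H1}, Cauchy--Schwarz and the bound $\|\nabla P_sf\|\leq\|f\|/\sqrt s$,
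\begin{equation*}
    |\nabla q(x)|\leq2e^{s-t/2}\big(P_{t/2-s}|\nabla P_sf|\big)(x)\leq2e^{s-t/2}\sqrt{q_{t-2s}(x)\,q(x)/s}.
\end{equation*}
Therefore
\begin{equation}\label{Eq grad q}
    |\nabla\log q|^2\leq CD^2/n\leq C\delta_1D.
\end{equation}

\textbf{Step 3. The map $\Psi$.} Let $\Theta=(e^{-\lambda_jt/2}e_j)_{j\geq0}$. Then $|\Theta|^2=q$ and $|\nabla\Theta|^2=\frac12\Delta q-\partial_tq$. Since $\int\Delta q/q=\int|\nabla\log q|^2$, the estimates (\ref{Eq energy}) and (\ref{Eq grad q}) give
\begin{equation*}
    \int\Big|\nabla\frac\Theta{\sqrt q}\Big|^2=\int\Big(-\partial_t\log q+\frac14|\nabla\log q|^2\Big)\leq(1+2\eta)D.
\end{equation*}
Let $\Psi$ consist of the coordinates of $\Theta/\sqrt q$ with $j\in\mathcal J$. Then $\int|\nabla\Psi|^2\leq(1+2\eta)D$, and $1-\eta\leq|\Psi|^2\leq1$ by (\ref{Eq window}). Using $q\geq1$ and (\ref{Eq grad q}),
\begin{equation*}
    \|\langle g,\Psi\rangle\|_{H^1}^2\leq CD(D/n)^{(1-\eta)D}|g|^2\leq Cn(D/n)^{\eta D}p^{-1}|g|^2.
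\end{equation*}
The function $D\log(n/D)$ is increasing for $D\leq n/e$, so $(n/D)^{\eta D}\geq(\delta_1n)^{\eta/\delta_1}\geq n^{\eta/2\delta_1}$. On the other hand $\sigma\geq(en)^{-6}$, because $\nu\geq e^{-n}$. Thus $\Psi$ is $\sigma$-spread. Proposition \ref{Prop sweepout} with $K^2=(1+2\eta)D$ and $\beta^2=1-\eta$ gives the bound on $w_p$.
\end{proof}

\section{Proof of Theorems \ref{Thm Weyl} and \ref{Thm comparison}}\label{Section proofs}

Let $n^{1/\delta}\leq p\leq e^{\delta n}$ and $d=d(n,p)$. We write $o(1)$ for quantities which tend to $0$ with $\delta$, uniformly in $M$, $n$ and $p$. It follows from (\ref{Def d}) that
\begin{equation}\label{Eq d}
    d\geq1/\delta,\qquad d\leq\delta n,\qquad d\log(n/d)=(1+o(1))\log p.
\end{equation}
Fix $\eta\in(0,\frac1{10})$ and let $\delta_1$ be given by Proposition \ref{Prop upper}. We take $\delta$ small in terms of $\eta$ and $\delta_1$.

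\subsection{Lower bounds}

Let $d_1=\lfloor(1-\eta)d\rfloor$ and let $C=C(\eta)$ be the constant of Theorem \ref{Thm lower}. By (\ref{Eq d}) we have $p>C^{d_1}(1+n/d_1)^{d_1-1}$. Hence for every $M$
\begin{equation}\label{Eq final lower}
    w_p(M)\geq(1-2\eta)\sqrt{d/2\pi}.
\end{equation}
With $t=\log(n/d)$, \ref{H4} and Lemma \ref{Lemma Z} give $pe^{-t\lambda_p}\leq Z(t)\leq e^{2d}$. By (\ref{Eq d}), this implies $\lambda_p\geq(1-o(1))d$.

\subsection{Proof of Theorem \ref{Thm Weyl}}

Let $D_0=(1+5\eta)d$. By (\ref{Eq d}) we have $p\leq(n/D_0)^{(1-2\eta)D_0}$. If $\nu\geq e^{-\delta d}$, Proposition \ref{Prop upper} applies with $D=D_0$. It gives $w_p(M)\leq(1+4\eta)\sqrt{D_0/2\pi}$ and $\lambda_p\leq(1+\eta)D_0$. Together with the lower bounds, this shows that $w_p(M)/\sqrt{d/2\pi}$ and $\lambda_p/d$ are both $1+O(\eta)$. The theorem follows by undoing the rescaling, since $(n-1)/n=1-o(1)$. \qed

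\subsection{Proof of Theorem \ref{Thm comparison}}

By Theorem \ref{Thm Weyl}, $w_p(\mathbb S)=(1+o(1))\sqrt{d/2\pi}$. So the first inequality follows from (\ref{Eq final lower}). For the second one it is enough to show that
\begin{equation}\label{Eq Bishop}
    \nu\,w_p(M)\leq(1+4\eta)\sqrt{D_0/2\pi}.
\end{equation}
Let $D=\max\{D_0,\delta_1^{-1}\log(1/\nu)\}$.

Suppose first that $D\leq\delta_1n$. Then $p\leq(n/D)^{(1-2\eta)D}$ by monotonicity in $D$, so Proposition \ref{Prop upper} applies. It remains to check that $\nu\sqrt D\leq\sqrt{D_0}$. This is clear if $D=D_0$. Otherwise $\nu\sqrt D=e^{-\delta_1D}\sqrt D\leq\delta_1^{-1/2}\leq\sqrt{D_0}$.

Suppose now that $D>\delta_1n$. Then $\nu\leq e^{-\delta_1^2n}$. We apply Proposition \ref{Prop sweepout} to the map $\Psi_\sigma$ of Lemma \ref{Lemma balls}, with $\beta=1$ and $K=2n/\sqrt\sigma=2n^4\nu^{-3/n}$. This gives $\nu\,w_p(M)\leq2n^4\nu^{1-3/n}$, which is less than $1$ because $n$ is large in terms of $\delta_1$. Thus (\ref{Eq Bishop}) holds in both cases. \qed

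\end{document}
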